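# On the turnpike property of potential MFG without monotonicity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Without monotonicity, the minimizers of a potential Mean Field Game need not converge, and there may be infinitely many optimal regimes. We prove that an arbitrarily small random potential $V(t,x)$ restores the turnpike property, for every $C^2$ coupling and in every dimension. Almost surely, exactly one trajectory is optimal for all times. All finite horizon minimizers approach it exponentially fast, at a rate at least proportional to the amplitude of $V$. We deduce the exponential convergence of the value function and a mean field limit which is uniform in time. We also prove the turnpike property for an open and dense set of deterministic time-dependent potentials.

## Introduction

Mean Field Games (MFG) were proposed by Lasry and Lions [23] and by Huang, Malhamé and Caines [17] to model the strategic interaction of a continuum of small agents. On the torus, their equilibria solve
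$$
\begin{cases}-\partial_tu-\Delta u+H(x,Du)=F(x,m)+V(t,x),\\ \partial_tm-\Delta m-\operatorname{div}(mD_pH(x,Du))=0.\end{cases}\tag{1}
$$
Here $m(t)$ is the distribution of the agents, $u$ is the value function of one of them, and $V$ is an exterior potential. The game is *potential* when $F$ is the derivative of a functional $\mathcal F$. In that case (1) is the optimality system of a control problem for the Fokker–Planck equation.

We study the turnpike property: over a long horizon, solutions forget their initial and terminal data exponentially fast and follow one distinguished trajectory. For $V=0$ this is known under monotonicity [4, 7], under smallness conditions [8, 12], under displacement monotonicity [10], and locally near a stable equilibrium [9]. See [5] for monotone games with common noise and [16] for discounted games with quadratic Hamiltonian.

For a general potential game the property is false. Periodic solutions were found in [11], and Masoero [24] showed that even the minimizers can stay away from all stationary states. What survives is the weak KAM description of [24] and of Cardaliaguet and Masoero [6]: the value function converges and the minimizers accumulate on calibrated curves. These works give neither uniqueness of the limit regime nor a rate.

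We show that both are recovered, with no structural or smallness condition on $\mathcal F$, as soon as the agents feel a typical time-dependent potential, however weak. Let $V$ be a smooth random potential of amplitude $\varepsilon$, with independent coefficients on successive unit time intervals. We prove that almost surely there is a single optimal trajectory $(\bar u,\bar m)$ on $\mathbb R$. Moreover, every minimizer on $[0,T]$ satisfies, for $2\le t\le T-2$,
$$
\|m(t)-\bar m(t)\|_\infty+\|Du(t)-D\bar u(t)\|_\infty\le \mathcal K_{\lfloor t\rfloor}\big(e^{-c\varepsilon t}+e^{-c\varepsilon(T-t)}\big).
$$
The constant $c>0$ is deterministic and independent of $\varepsilon$, and $(\mathcal K_k)$ is a stationary sequence of subexponential growth. Finitely many random coefficients per unit of time suffice, and their number does not depend on $\varepsilon$.

As in [6, 24], the results concern the equilibria which are minimizers. The potential is known to the agents in advance, so each realization is an ordinary deterministic MFG and not a game with common noise.

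The closest earlier results concern randomly forced Hamilton–Jacobi equations on finite dimensional manifolds. There, uniqueness and hyperbolicity of the global minimizer, and exponential convergence, were established in [13, 18, 19, 20] for Lagrangians given by a kinetic energy and the random forcing. We take from [20] the idea of deriving quadratic growth of the action from the almost everywhere second differentiability of a concave function of the noise. In our problem the state space is infinite dimensional and the optimality system defines no flow. In addition, the unperturbed dynamics is arbitrary and may be much stronger than the forcing. The result can also be viewed as an analogue, in the time variable, of the destruction of phase coexistence by random fields [1].

The paper has three sections. The first one contains deterministic estimates on pairs of optimal trajectories. The main ones are a sharp bound on the cost of exchanging them, in the spirit of Mather's crossing lemma [25], and a determining modes inequality, in the spirit of [15].

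In the second section we prove the main result, Theorem 2.1. We then deduce the exponential convergence of the value function to a unique corrector, and the convergence of the $N$-agent problem uniformly in time.

The third section examines the role of time dependence. In the example of [24], no small autonomous potential restores uniqueness. On the other hand, the turnpike property always holds for an open and dense set of time-dependent potentials, and for some arbitrarily small periodic ones.

### Assumptions and definitions

**Notation.** We write $\mathcal P$ for the set of probability measures on $\mathbb T^d$, $\mathbf d$ for the 1-Wasserstein distance, and $\langle f,m\rangle=\int f\,dm$. Measures are identified with their densities. A function on $\mathcal P$ is *smooth* if it has the form $g(\langle\varphi_1,m\rangle,\dots,\langle\varphi_i,m\rangle)$ with $g,\varphi_1,\dots,\varphi_i$ smooth. Such functions are dense in $C(\mathcal P)$.

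**Assumptions.** We work under the assumptions of [24].

1. $H$ is $C^2$ and, for some $\bar C>0$ and $\kappa\in(0,1)$,
$$\bar C^{-1}I\le D_{pp}H\le \bar CI,\qquad |D_{xx}H|\le \bar C(1+|p|)^{1+\kappa},\qquad |D_{xp}H|\le \bar C(1+|p|)^\kappa .$$
2. $\mathcal F:\mathcal P\to\mathbb R$ is $C^2$, that is, $F=\delta\mathcal F/\delta m$ and $\delta^2\mathcal F/\delta m^2$ exist and are continuous. Moreover $D^2_{xx}F$ is bounded.

A *potential* is a function $V$ with $\|V\|_{W^{2,\infty}(\mathbb R\times\mathbb T^d)}\le R$. We take $R=2$ except in Section 3.

**Minimization problems.** A pair $\gamma=(m,w)$ is *admissible* if $m$ is a continuous curve in $\mathcal P$, $w=\alpha m$ with $\alpha\in L^2_{loc}(m\,dt)$, and $\partial_tm-\Delta m+\operatorname{div}w=0$. We set
$$
\mathcal L(m,w)=\int H^*(x,-\alpha)\,dm+\mathcal F(m),\qquad A_V(\gamma;p,q)=\int_p^q\big(\mathcal L(\gamma(t))+\langle V(t),m(t)\rangle\big)\,dt,
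$$
and, for $G\in C(\mathcal P)$,
$$
\mathcal U_G(T,m_0)=\inf\{A_V(\gamma;0,T)+G(m(T)):\ m(0)=m_0\}.
$$

We say that $\gamma$ is **optimal** on an open interval if $\alpha$ is locally bounded and, on each compact subinterval, $\gamma$ minimizes $A_V$ among admissible pairs with the same endpoints. A *competitor* of $\gamma$ is an admissible pair which coincides with $\gamma$ outside such a subinterval. Its *extra cost* is the difference of the two actions.

We use the following standard facts [3, 23]; the term $V$ does not affect their proofs. The function $\mathcal U_G$ is continuous in $m_0$ and satisfies the dynamic programming principle. If $G$ is smooth, minimizers exist. Each of them has a drift $\alpha=-D_pH(x,Du)$, bounded and Lipschitz in $x$, where $(u,m)$ solves (1) with $u(T)=\frac{\delta G}{\delta m}(m(T),\cdot)$. In particular, minimizers are optimal on $(0,T)$.

**Random potentials.** Fix functions $\psi_j\in C_c^\infty((0,1)\times\mathbb T^d)$, $j\ge1$, whose span is dense in $L^2$, normalized so that $\sum_j\|\psi_j\|_{C^{j+1}}\le1$. Let $\xi_{k,j}$ be i.i.d. random variables whose law has a bounded density and support $[-1,1]$. For $\varepsilon\in(0,1]$ and $n\in\mathbb N\cup\{\infty\}$ we define
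$$
V_\xi(t,x)=\varepsilon\sum_{k\in\mathbb Z}\sum_{j\le n}\xi_{k,j}\,\psi_j(t-k,x),\qquad \ell_{k,j}(m)=\int_k^{k+1}\langle\psi_j(t-k),m(t)\rangle\,dt .
$$
Every derivative of $V_\xi$ is $O(\varepsilon)$, and $|\ell_{k,j}(m)|\le1$. The coefficient $\xi_{k,j}$ enters the action through the term $\varepsilon\xi_{k,j}\ell_{k,j}(m)$.

Unless stated otherwise, the constants $C,c>0$ depend only on $H$, $\mathcal F$, $R$, $(\psi_j)$ and the bound on the density. They do not depend on $\varepsilon$, on $n$, or on the length of the time intervals.

## 1. Optimal trajectories

### 1.1 Regularity, gluing and compactness

The first lemma is proved in the Appendix.

**Lemma 1.1.** *Let $\gamma$ be optimal on $(a,b)$. Then $\alpha=-D_pH(x,Du)$, where $u\in C^{1,2}$ and $(u,m)$ solves (1). On $[a+\delta,b-\delta]\times\mathbb T^d$ we have $m\ge c_\delta>0$, and the $C^{1/4}$ norms of $m$ and $Du$ are at most $C_\delta$.*

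We call the interval $[k,k+1]$ the *site* $k$. The sites considered below always lie at distance at least $1$ from the ends of the intervals of optimality. For two optimal trajectories $\gamma^0,\gamma^1$ we write
$$
\rho=m^1-m^0,\qquad v=u^1-u^0,\qquad d_k=\sup_{t\in[k,k+1]}\big(\|\rho(t)\|_\infty+\|Dv(t)\|_\infty\big)\le C .
$$

Let $\zeta=-D\Delta^{-1}\rho$, so that $\operatorname{div}\zeta=-\rho$ and $\|\zeta\|_\infty\le C\|\rho\|_\infty$. For a Lipschitz function $\theta(t)\in[0,1]$, the pair
$$
\gamma^\theta=(1-\theta)\gamma^0+\theta\gamma^1+\dot\theta\,(0,\zeta)
$$
is admissible. Its density is bounded above and below, and $\gamma^\theta+\gamma^{1-\theta}=\gamma^0+\gamma^1$. If $|\dot\theta|\le1$, then $|\gamma^\theta-\gamma^0|\le Cd_k$ on the site $k$.

**Lemma 1.2.** *(i) If $\gamma$ is optimal on $(p-1,q+1)$, then $A_V(\gamma;p,q)\le A_V(\gamma';p,q)+C$ for every admissible $\gamma'$.*

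*(ii) Let $V_i\to V$ locally uniformly. Let $\gamma_i$ be optimal for $V_i$ on intervals which eventually contain each compact subset of an open interval $I$. Then a subsequence of $(m_i,Du_i)$ converges locally uniformly in $I$, and the limit is optimal for $V$ on $I$.*

*In particular, every potential has a trajectory which is optimal on $\mathbb R$.*

*Proof.* (i) The integrand of $A_V$ is bounded below, and it is bounded along $\gamma$, so we may assume $q-p\ge4$. We may also replace $\gamma'$ by a minimizer on $[p,q]$ with the same initial datum and free final state. Glue $\gamma$ to $\gamma'$ on $[p+1,p+2]$, and back on $[q-2,q-1]$. These two pieces have bounded cost, and the optimality of $\gamma$ gives the claim.

(ii) Lemma 1.1 gives a subsequence converging to some $\gamma$. Suppose that $\gamma$ can be strictly improved on $[p,q]\subset I$. Glue $\gamma_i$ to $\gamma$ just before $p$, follow the improvement, and glue back just after $q$. The glued pieces converge uniformly to $\gamma$, so this improves $\gamma_i$ for large $i$, a contradiction.

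For the last statement, apply (ii) to minimizers on $[-i,i]$. ∎

### 1.2 Exchanging two trajectories

Let $p<q$ be integers, $|\dot\theta|\le1$ and $\theta(p),\theta(q)\in\{0,1\}$. The cost of the exchange is
$$
\Xi(p,q)=\int_p^q\big(\mathcal L(\gamma^\theta)+\mathcal L(\gamma^{1-\theta})-\mathcal L(\gamma^0)-\mathcal L(\gamma^1)\big)\,dt .
$$
Adding a potential to $\mathcal L$ does not change this quantity. The next lemma shows that a slow exchange of nearby trajectories is cheap, although $\mathcal L$ is not convex.

**Lemma 1.3.** *There is a bounded nondecreasing function $\varpi$, with $\varpi(0^+)=0$, such that, if $\gamma^0,\gamma^1$ are optimal for potentials which agree on $[p,q]$,*
$$
\Xi(p,q)\le\sum_{p\le k<q}\Big(C_1\int_k^{k+1}\dot\theta^2dt+\varpi(d_k)\Big)d_k^2 .\tag{2}
$$

*Proof.* On the convex set $\{c\le m\le C,\ |w|\le C\}$, the functional $\mathcal L$ has a bounded and uniformly continuous second derivative in the sup norm. Write $Y=\gamma^1-\gamma^0$ and $Z=(0,\zeta)$, and let $\mathcal L''$ be the Hessian at $\gamma^0(t)$. We have
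$$\gamma^\theta-\gamma^0=\theta Y+\dot\theta Z,\qquad \gamma^{1-\theta}-\gamma^0=(1-\theta)Y-\dot\theta Z .$$
Expand the integrand of $\Xi$ at $\gamma^0(t)$. The first order terms cancel. With $\sigma=\theta(1-\theta)$, what remains on the site $k$ is
$$
-\sigma\,\mathcal L''(Y,Y)-\dot\sigma\,\mathcal L''(Y,Z)+\dot\theta^2\mathcal L''(Z,Z)+o(d_k^2).
$$
Up to the same error, we may replace $\mathcal L''(Y,\cdot)$ by $\mathcal L'(\gamma^1)-\mathcal L'(\gamma^0)$. Now
$$
\mathcal L'(\gamma^i)(\delta m,\delta w)=\int\big(F(x,m^i)-H(x,Du^i)\big)\delta m-Du^i\cdot\delta w .
$$
The equations (1) and $\operatorname{div}\zeta=-\rho$ therefore give
$$
\big(\mathcal L'(\gamma^1)-\mathcal L'(\gamma^0)\big)Y=-\frac{d}{dt}\langle v,\rho\rangle,\qquad \big(\mathcal L'(\gamma^1)-\mathcal L'(\gamma^0)\big)Z=-\langle v,\rho\rangle .
$$
So the integrand equals $\frac{d}{dt}(\sigma\langle v,\rho\rangle)+O(\dot\theta^2d_k^2)+o(d_k^2)$, with uniform errors. Since $\sigma(p)=\sigma(q)=0$, we obtain (2). ∎

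We will use the lemma as follows. Let $\gamma^0,\gamma^1$ be optimal for the same potential. Suppose that $\theta$ rises from $0$ to $1$ on $[p,q]$, equals $1$ on $[q,p']$, and returns to $0$ on $[p',q']$. Then $\gamma^{1-\theta}$ is a competitor of $\gamma^1$, and its extra cost is nonnegative. Hence
$$
A_V(\gamma^\theta;p,q')-A_V(\gamma^0;p,q')\le\Xi(p,q)+\Xi(p',q').\tag{3}
$$
If the two transitions take place on single sites $k$ and $k'$, the right-hand side is at most $C(d_k^2+d_{k'}^2)$.

### 1.3 Finitely many observables control the distance

**Lemma 1.4.** *There is an integer $n_0$ with the following property. Set $\ell_k=(\ell_{k,j})_{j\le n_0}$. If $\gamma^0,\gamma^1$ are optimal for the same potential, then for $p<k<q$*
$$
d_k^2\le C\sum_{p<i<q}8^{-|i-k|}|\ell_i(\rho)|^2+8^{-(k-p)}d_p^2+8^{-(q-k)}d_q^2 .\tag{4}
$$
*Consequently,*
$$
\sum_{p<k<q}d_k^2\le C\sum_{p<k<q}|\ell_k(\rho)|^2+C(d_p^2+d_q^2).\tag{5}
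$$

*Proof.* It suffices to find $n_0$ and $C$ such that
$$
d_k^2\le\tfrac1{10}(d_{k-1}^2+d_{k+1}^2)+C|\ell_k(\rho)|^2 .
$$
Indeed, $\frac1{10}(8+\frac18)<1$, so (4) then follows from the discrete maximum principle, and (5) by summation.

If there are no such constants, then for every $i$ there is a pair of trajectories with
$$d_0^2>\tfrac1{10}(d_{-1}^2+d_1^2)+i\sum_{j\le i}|\ell_{0,j}(\rho)|^2 .$$
The differences satisfy
$$
\partial_t\rho-\Delta\rho=\operatorname{div}(b\rho+aDv),\qquad |\partial_tv+\Delta v|\le C(\|\rho\|_\infty+\|Dv\|_\infty),
$$
where $b=D_pH(x,Du^1)$ is bounded and $a=m^0\int_0^1D_{pp}H(x,Du^0+\tau Dv)\,d\tau$ satisfies $cI\le a\le CI$.

The functions $\rho/d_0$ and $Dv/d_0$ are bounded on $[-1,2]\times\mathbb T^d$. By interior Hölder estimates for the heat equation, a subsequence converges uniformly on $[0,1]\times\mathbb T^d$ to a nonzero pair $(\rho_\infty,Dv_\infty)$.

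The function $\rho_\infty$ is orthogonal to all the $\psi_j$, so it vanishes. The first equation then gives $\operatorname{div}(a_\infty Dv_\infty)=0$, where $a_\infty\ge cI$ is a weak-$*$ limit of $a$. Testing with $v_\infty$ yields $Dv_\infty=0$, a contradiction. ∎

## 2. The turnpike in a random environment

**Theorem 2.1.** *There is $c>0$ such that, for every $\varepsilon\in(0,1]$ and every $n_0\le n\le\infty$, the following holds almost surely for $V=V_\xi$.*

*(i) Exactly one trajectory $\bar\gamma=(\bar m,\bar w)$ is optimal on $\mathbb R$. In particular it is stationary under integer time shifts.*

*(ii) There is a stationary sequence of finite random variables $\mathcal K_k\ge1$, with $\log\mathcal K_k=o(|k|)$ as $|k|\to\infty$, such that every trajectory optimal on an interval $(a,b)$ satisfies, for $a+2\le t\le b-2$,*
$$
\|m(t)-\bar m(t)\|_\infty+\|Du(t)-D\bar u(t)\|_\infty\le\mathcal K_{\lfloor t\rfloor}\big(e^{-c\varepsilon(t-a)}+e^{-c\varepsilon(b-t)}\big).\tag{6}
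$$

The proof has three steps. We first find rare stretches of time on which all optimal trajectories come close together. These stretches allow us to compare trajectories of different environments, which gives uniqueness and a quadratic growth of the action. Finally, we play this growth against the low cost of slow exchanges.

We let $\xi$ range in the compact product space $\Omega$ defined by $|\xi_{k,j}|\le2$. The map $\xi\mapsto V_\xi$ is continuous for locally uniform convergence.

### 2.1 Stretches of synchronization

A quadratic penalty around a suitable curve would force all minimizers to follow that curve. The potential is only linear in $m$, but we can produce such a penalty by the device used to find farthest points of a set [14]: subtract a square, minimize, and linearize.

**Lemma 2.2.** *For every integer $L\ge4$ there is an open set $\mathcal O_L\subset\Omega$ of positive probability, depending only on $V_\xi|_{[0,L]}$, with the following property. If $\xi\in\mathcal O_L$, any two trajectories optimal for $V_\xi$ on $(-2,L+2)$ satisfy $\sum_{k=0}^{L-1}d_k^2\le C/\varepsilon$.*

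*Proof.* In this proof actions are computed on $[0,L]$ and sums run over $0\le k<L$. The functional
$$J(\gamma)=A_0(\gamma)-\frac\varepsilon2\sum_k|\ell_k(m)|^2$$
is bounded below. Choose $\hat\gamma$ with $J(\hat\gamma)\le\inf J+1$. Set $\xi^*_{k,j}=-\ell_{k,j}(\hat m)\in[-1,1]$ for $0\le k<L$ and $j\le n_0$, and let the other coefficients vanish. Completing the square, we get for every admissible $\gamma$
$$
A_{V_{\xi^*}}(\gamma)-A_{V_{\xi^*}}(\hat\gamma)=J(\gamma)-J(\hat\gamma)+\frac\varepsilon2\sum_k|\ell_k(m-\hat m)|^2 .\tag{7}
$$

Let $\mathcal O_L$ be the set where $|V_\xi-V_{\xi^*}|<1/L$ on $[0,L]\times\mathbb T^d$. It is open, and it has positive probability because $\xi^*$ lies in the support of the law.

If $\xi\in\mathcal O_L$ and $\gamma$ is optimal for $V_\xi$, then Lemma 1.2(i) bounds the left-hand side of (7) by $C+2$. Thus $\sum_k|\ell_k(m-\hat m)|^2\le C/\varepsilon$. We apply this to both trajectories and use (5). ∎

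Let $\Omega_0$ be the set of $\xi$ such that, for every $L$, the shifted sequence $(\xi_{k+i,j})_{k,j}$ belongs to $\mathcal O_L$ for arbitrarily large positive and negative $i$. This set has probability one, and it is invariant under changes of finitely many coefficients.

Suppose that two elements of $\Omega_0$ differ in finitely many coefficients. By Lemma 2.2, any corresponding trajectories optimal on $\mathbb R$ satisfy
$$
\liminf_{k\to-\infty}d_k=\liminf_{k\to+\infty}d_k=0 .\tag{8}
$$

### 2.2 Uniqueness and quadratic growth

**Proposition 2.3.** *Almost surely, exactly one trajectory $\bar\gamma$ is optimal on $\mathbb R$. There is a stationary sequence $(K_k)$, with $\mathbb E\sqrt{K_k}\le C$, such that every competitor $\tilde\gamma$ of $\bar\gamma$ with extra cost $\mathcal B$ satisfies*
$$
|\ell_k(\tilde m-\bar m)|^2\le\frac{K_k}{\varepsilon}\,\mathcal B\qquad\text{for all }k\in\mathbb Z.\tag{9}
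$$

*Proof.* Fix $k\in\mathbb Z$, $j\le n_0$ and $\xi\in\Omega_0$, and write $\ell=\ell_{k,j}$. Let $\xi^s$ be obtained by giving $\xi_{k,j}$ the value $s\in[-2,2]$. Let $A_s$ be the corresponding action, so that $A_{s'}=A_s+\varepsilon(s'-s)\ell$.

*Step 1: comparison of two environments.* Let $\gamma_s,\gamma_{s'}$ be optimal on $\mathbb R$ for $\xi^s,\xi^{s'}$, and let $\tilde\gamma$ be a competitor of $\gamma_s$ with extra cost $\mathcal B$. We claim that
$$
\varepsilon(s'-s)\big(\ell(m_{s'})-\ell(\tilde m)\big)\le\mathcal B .\tag{10}
$$

Exchange $\gamma^0=\gamma_s$ and $\gamma^1=\gamma_{s'}$ on two sites $k_-<k_+$, so far apart that the site $k$ and the support of $\tilde\gamma-\gamma_s$ lie between them. Then $\gamma^\theta$ is a competitor of $\gamma_s$. The curve $\gamma^{1-\theta}$, with its middle part $\gamma_s$ replaced by $\tilde\gamma$, is a competitor of $\gamma_{s'}$.

Both extra costs are nonnegative. Adding them and using (2), we find
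$$
0\le C(d_{k_-}^2+d_{k_+}^2)+\mathcal B+\varepsilon(s'-s)\big(\ell(\tilde m)-\ell(m_{s'})\big).
$$
The claim follows from (8).

*Step 2: uniqueness.* Let $y^-(s)\le y^+(s)$ be the minimum and the maximum of $\ell$ over the trajectories optimal on $\mathbb R$ for $\xi^s$. By Lemma 1.2(ii) they are attained and are semicontinuous functions of the environment, hence Borel.

Taking $\tilde\gamma=\gamma_s$ in (10) gives $y^+(s')\le y^-(s)$ whenever $s<s'$. So $y^+$ is nonincreasing, and $y^+=y^-$ outside a countable set.

By Fubini's theorem, almost surely all trajectories optimal on $\mathbb R$ have the same values of $\ell_{k,j}$, for all $k$ and all $j\le n_0$. Letting $p\to-\infty$ and $q\to+\infty$ in (4) shows that they coincide.

*Step 3: quadratic growth.* With $s=\xi_{k,j}$, set
$$
M_{k,j}=1+\sup_{s'\in[-2,2],\ s'\ne s}\frac{|y^+(s')-y^+(s)|}{|s'-s|}.
$$
By monotonicity the supremum can be taken over rational $s'$, so $M_{k,j}$ is measurable.

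The function $y^+$ has total variation at most $2$. By the Hardy–Littlewood maximal inequality, the set of $s$ where the supremum exceeds $\tau$ has Lebesgue measure at most $C/\tau$. Since $\xi_{k,j}$ has a bounded density and is independent of the other coefficients, $\mathbb P(M_{k,j}>\tau)\le C/\tau$. In particular $\mathbb E\sqrt{M_{k,j}}\le C$.

Write $M=M_{k,j}$ and $\delta=\ell(\bar m)-\ell(\tilde m)\in[-2,2]$. Apply (10) with $s'=s+\delta/(2M)\in[-2,2]$ and with a trajectory attaining $y^+(s')$. This gives
$$
\mathcal B\ge\varepsilon\frac{\delta}{2M}\big(\delta+y^+(s')-y^+(s)\big)\ge\frac{\varepsilon\delta^2}{4M}.
$$
Hence (9) holds with $K_k=4\sum_{j\le n_0}M_{k,j}$. ∎

### 2.3 Exponential convergence

For $r\ge1$, let $D_k(r)$ be the supremum of $d_k$ over all pairs of trajectories optimal on $(k-r,k+1+r)$. By Lemma 1.2(ii), it is an upper semicontinuous function of $\xi$. By the same lemma and uniqueness, $D_k(r)\to0$ almost surely as $r\to\infty$. We also set
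$$
K_k^*=1+\sum_{i\in\mathbb Z}4^{-|i-k|}K_i,\qquad\text{so that }\ \mathbb E\sqrt{K_k^*}\le C .
$$

Group the sites into blocks $B_j=\{jL,\dots,(j+1)L-1\}$. Given parameters $\Gamma,\Gamma',\eta,h$, we call a block *good* if

- at least half of its sites satisfy $K_k^*\le\Gamma$, and
- all of its sites satisfy $K_k^*\le\Gamma'$ and $D_k(h)\le\eta$.

We choose the parameters in the following order. Here $C_1$ is the constant in (2), and $C_0$ is the constant in (12) below, which depends on none of them.

1. Choose $\Gamma$, independent of $\varepsilon$, with $\mathbb P(K_0^*>\Gamma)\le1/40$.
2. Set $L=\lceil32C_0C_1\Gamma/\varepsilon\rceil$.
3. Choose $\Gamma'$ with $L\,\mathbb P(K^*_0>\Gamma')\le1/40$.
4. Choose $\eta>0$ with $\varpi(\eta)\le\varepsilon/(16C_0L\Gamma')$.
5. Choose an integer $h\ge1$ with $L\,\mathbb P(D_0(h)>\eta)\le1/40$.

By Markov's inequality, a block is bad with probability at most $1/10$.

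**Lemma 2.4.** *Let $\gamma$ be optimal on $((j-J)L-h-2,\,(j+J)L+h+2)$, where $J\ge1$. Let $\nu$ be the number of $i\in\{0,\dots,J-1\}$ such that both $B_{j+i}$ and $B_{j-1-i}$ are good. Then the distance between $\gamma$ and $\bar\gamma$ satisfies*
$$
d_k^2\le C\varepsilon^{-1}K_k^*\,2^{-\nu}\qquad\text{for }k\in B_j .\tag{11}
$$

*Proof.* We may assume $j=0$. Call $B_i\cup B_{-1-i}$ the *level* $i$, and say that it is good if both blocks are good. Let $W_i=2^{\nu_i}$, where $\nu_i$ is the number of good levels smaller than $i$.

Let $\beta_i$ be the infimum of the extra costs of the competitors of $\bar\gamma$ which coincide with $\gamma$ on $[-(i+1)L,(i+1)L]$. The sequence $\beta_i$ is nondecreasing, and $\beta_i\le C$ by (3). Define
$$
\Lambda=\max\Big(2^{-\nu},\ \max_{0\le i<J}\beta_i/W_i\Big).
$$

By (9), a site $k$ of level $i$ satisfies $|\ell_k(\rho)|^2\le\varepsilon^{-1}K_k\Lambda W_i$. Insert this into (4), with $p=-JL-1$ and $q=JL$. The weight $W$ changes by at most a factor $2$ between neighbouring sites. The boundary terms are handled by $d_p^2+d_q^2\le C\le C\Lambda2^{\nu}$ and $2^\nu\le2W_{J-1}$. We obtain
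$$
d_k^2\le C_0\,\varepsilon^{-1}K_k^*\,\Lambda W_i\qquad\text{for every site $k$ of level }i.\tag{12}
$$

Suppose that the level $i\ge1$ is good. Let $\theta$ rise from $0$ to $1$ across $B_{-1-i}$ and return to $0$ across $B_i$. In each of these blocks, we let it move only on the sites where $K_k^*\le\Gamma$, and at constant speed. Then $\int\dot\theta^2\le2/L$ on each block, and $d_k\le\eta$ at all of its sites. By (3), (2) and (12),
$$
\beta_{i-1}\le2\,C_0\varepsilon^{-1}\Lambda W_i\Big(\frac{2C_1\Gamma}{L}+\varpi(\eta)L\Gamma'\Big)\le\frac14\Lambda W_i .\tag{13}
$$

We claim that $\Lambda\le C2^{-\nu}$. This is clear if $\Lambda=2^{-\nu}$, so suppose that $\Lambda=\beta_i/W_i$ for some $i$. If there were a good level above $i$, the first one, $i'$, would satisfy $W_{i'}\le2W_i$. Then (13) would give
$$\Lambda W_i=\beta_i\le\beta_{i'-1}\le\tfrac12\Lambda W_i,$$
which is impossible. Hence $W_i\ge2^{\nu-1}$, and the claim follows from $\beta_i\le C$. Now (11) is (12) at the level $0$. ∎

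*Proof of Theorem 2.1.* Part (i) is contained in Proposition 2.3.

Let $\pi\le1/10$ be the probability that a block is bad. By the ergodic theorem, almost surely the number of bad blocks with index in $[j,j')$ is $\pi(j'-j)+o(|j|+|j'|)$. Therefore
$$
X_j=\sup_{J\ge0}\Big(\#\{\text{bad blocks with index in }[j-J,j+J)\}-\frac J2\Big)
$$
is finite, and $X_j=o(|j|)$. In Lemma 2.4 we have $\nu\ge J/2-X_j$.

Given $k$ and $r$, apply that lemma with $j=\lfloor k/L\rfloor$ and $J=\lfloor(r-h-2)/L\rfloor-1$. If $J<1$, use $D_k(r)\le C$ instead. In both cases
$$
D_k(r)\le C_\varepsilon\sqrt{K_k^*}\;2^{X_j/2}\,2^{-r/(4L)},
$$
where $C_\varepsilon$ is deterministic. Since $L\le C/\varepsilon$, the last factor is at most $e^{-c\varepsilon r}$.

By the Borel–Cantelli lemma, $K_k^*\le|k|^3$ for large $|k|$. So the stationary sequence
$$\mathcal K_k=e^{2c}\Big(1+\sup_{r\in\mathbb N,\,r\ge1}D_k(r)e^{c\varepsilon r}\Big)$$
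is finite and satisfies $\log\mathcal K_k=o(|k|)$. Taking $k=\lfloor t\rfloor$ and $r=\lfloor\min(t-a,b-t)\rfloor-1$ gives (6). ∎

### 2.4 Convergence of the value functions

We keep the assumptions of Theorem 2.1. For a minimizer of $\mathcal U_0(T,m_0)$, let $u^T$ be the associated solution of (1) with $u^T(T)=0$.

**Theorem 2.5.** *Almost surely the following holds.*

*(i) There are $\chi\in C(\mathcal P)$ and $C_\xi<\infty$ such that, for all $G\in C(\mathcal P)$ and $T\ge6$,*
$$\operatorname{osc}_{\mathcal P}\big(\mathcal U_G(T,\cdot)-\chi\big)\le C_\xi\,e^{-c\varepsilon T/2}.$$

*(ii) The quantities $\mathcal U_0(T,m_0)/T$ and $u^T(0,x)/T$ converge to deterministic constants, uniformly in $m_0$, in $x$ and in the choice of the minimizer.*

By (i), a family of continuous functions satisfying the dynamic programming principle for all $t\ge0$ equals $\chi$ at time $0$, up to a constant. In this sense the corrector is unique.

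*Proof.* (i) Let $G,G'$ be smooth, and take minimizers for $(m_0,G)$ and $(m_0',G')$. Exchanging them on the site $k=\lfloor T/2\rfloor$ produces admissible curves for $(m_0,G')$ and $(m_0',G)$. By (2),
$$
\mathcal U_{G'}(T,m_0)+\mathcal U_G(T,m_0')\le\mathcal U_G(T,m_0)+\mathcal U_{G'}(T,m_0')+CD_k(k-1)^2 .
$$
Since $\log\mathcal K_k=o(k)$, this gives $\operatorname{osc}(\mathcal U_G-\mathcal U_{G'})\le C_\xi e^{-c\varepsilon T/2}$. By density, the bound holds for all continuous $G,G'$.

By dynamic programming, a longer horizon amounts to another continuous terminal cost at time $T$. So $\mathcal U_0(T,\cdot)$ is Cauchy modulo constants, and its limit $\chi$ satisfies the estimate.

(ii) By Lemma 4.1, $Du^T$ is bounded on $[0,T]$. Lemma 1.2(i), applied to $\bar\gamma$ and to the minimizer, gives $|\mathcal U_0(T,m_0)-A_V(\bar\gamma;0,T)|\le C$. By the ergodic theorem, $\mathcal U_0/T$ tends to $-\lambda_\varepsilon:=\mathbb EA_V(\bar\gamma;0,1)$.

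Integrating the first equation of (1), we get
$$
u^T(0,x)=\int_0^T\!\!\int\big(F(y,m)+V-H(y,Du^T)\big)\,dy\,dt+O(1).
$$
By (6), replacing $(Du^T,m)$ with $(D\bar u,\bar m)$ changes the integral by $o(T)$. The ergodic theorem applies again. ∎

### 2.5 The mean field limit

In this subsection we also assume that $D^2_{xx}F$ and $D^2_{xy}\frac{\delta^2\mathcal F}{\delta m^2}$ are continuous. Write $m^N_{\mathbf x}=\frac1N\sum_i\delta_{x_i}$. Then $\mathcal F(m^N_{\mathbf x})$ is $C^2$ in $\mathbf x$, with $N|D^2_{x_ix_i}\mathcal F(m^N_{\mathbf x})|\le C$.

For fixed $\xi$, consider $N$ agents with dynamics $dX^i=\alpha^idt+\sqrt2\,dB^i$ and empirical measure $m^N(t)$. They jointly minimize
$$
\mathbb E^B\int_a^b\Big(\frac1N\sum_iH^*(X^i,-\alpha^i)+\mathcal F(m^N)+\langle V_\xi,m^N\rangle\Big)dt ,
$$
where $\mathbb E^B$ is the expectation over the Brownian motions. For the optimally controlled system, set
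$$
e_k(N,r)=\sup\ \mathbb E^B\sup_{t\in[k,k+1]}\mathbf d\big(m^N(t),\bar m(t)\big).
$$
The first supremum is over all $a\le k-r$, all $b\ge k+1+r$ and all initial positions.

**Theorem 2.6.** *Almost surely, $e_k(N,r)\to0$ as $\min(N,r)\to\infty$. Consequently $\sup_k\mathbb E\,e_k(N,r)\to0$.*

Thus the limits of many agents and of long horizon can be taken in any order. The argument is the usual compactness proof of the mean field limit [21], combined with Theorem 2.1(i).

*Proof.* Fix $\xi$ for which $\bar\gamma$ is unique. Take a sequence of problems with $N\to\infty$, $a\to-\infty$ and $b\to+\infty$.

The value function $\mathcal V^N$ solves the equation of Lemma 4.1, so $N|D_{x_i}\mathcal V^N|\le C$. Hence the optimal drifts $\alpha^i=-D_pH(X^i,ND_{x_i}\mathcal V^N)$ are bounded. Moreover, $\mathcal V^N(t,\cdot)$ is a $C$-Lipschitz function of $m^N_{\mathbf x}$, which we extend to $\mathcal P$.

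The pairs $(m^N,\frac1N\sum_i\alpha^i\delta_{X^i})$ are tight on bounded time intervals. They solve the Fokker–Planck equation up to martingales of size $N^{-1/2}$. Along a subsequence, they therefore converge in law to a random admissible pair $\gamma$ on $\mathbb R$ with bounded drift.

Fix an integer $\tau\ge1$. Along a further subsequence, $\mathcal V^N(\tau,\cdot)-c_N$ converges uniformly to some $G\in C(\mathcal P)$, for suitable constants $c_N$. Let
$$\Phi(\mu)=\inf\{A_V(\gamma';-\tau,\tau)+G(m'(\tau)):\ m'(-\tau)=\mu\}.$$
If $m^N_{\mathbf x^N}\to\mu$, then $\limsup(\mathcal V^N(-\tau,\mathbf x^N)-c_N)\le\Phi(\mu)$. To see this, approximate $G$ by a smooth function, let all agents use the Lipschitz feedback of a minimizer, and apply the law of large numbers.

Dynamic programming, the lower semicontinuity of the action and Fatou's lemma now give
$$
\mathbb E^B\big[A_V(\gamma;-\tau,\tau)+G(m(\tau))-\Phi(m(-\tau))\big]\le0 .
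$$
The bracket is nonnegative, so it vanishes almost surely. As $\tau$ is arbitrary, $\gamma$ is optimal on $\mathbb R$, and hence $\gamma=\bar\gamma$.

This proves the first statement. The second follows from stationarity and dominated convergence. ∎

## 3. The role of time dependence

### 3.1 Autonomous potentials are not enough

For $V=0$, let $-\lambda=\lim_T\mathcal U_0(T,\cdot)/T$, and let $-\bar\lambda$ be the infimum of $\mathcal L$ over stationary admissible pairs. After a rescaling of time, [24, Section 3.2] provides data satisfying our assumptions for which $\lambda>\bar\lambda$.

For these data, let $V=V(x)$ satisfy $2\|V\|_\infty<\lambda-\bar\lambda$. The strict inequality persists, because each constant changes by at most $\|V\|_\infty$. By Lemma 1.2(i), no trajectory optimal on $\mathbb R$ is then stationary. The time translates of any one of them give infinitely many optimal trajectories, so Theorem 2.1(i) has no analogue for autonomous potentials.

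The random potential does not suppress the oscillations of this example. Let $\chi_0$ be a corrector of the unperturbed problem [24]. The quantity
$$A_0(\bar\gamma;0,1)+\lambda+\chi_0(\bar m(1))-\chi_0(\bar m(0))$$
is nonnegative. Since $|\lambda_\varepsilon-\lambda|\le\varepsilon$, its expectation is at most $2\varepsilon$. As $\varepsilon\to0$, every limit law of $\bar\gamma$ is therefore carried by calibrated curves of the unperturbed game. The turnpike stays close, in probability, to the projected Mather set of [24], and the potential determines how it moves there.

### 3.2 Generic deterministic potentials

We say that $V$ has the *uniform turnpike property* if exactly one trajectory is optimal on $\mathbb R$ and (6) holds with a constant prefactor and some positive rate.

**Theorem 3.1.** *Let $2\le l\le\infty$. The potentials with the uniform turnpike property contain an open and dense subset of $C^l_b(\mathbb R\times\mathbb T^d)$. They also include time-periodic potentials arbitrarily close to $0$, for which the turnpike is periodic.*

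*Proof.* Fix $V_0\in C^l_b$ and $\varepsilon\in(0,1]$, and take $R=\|V_0\|_{C^2}+2$.

*Step 1: a potential with uniform quadratic growth.* Minimize $A_{V_0}-\frac\varepsilon2\sum_k|\ell_k|^2$ on $[-L,L]$, with a fixed initial datum, and define $\xi^*$ from the minimizer as in Lemma 2.2. By the identity (7), this curve also minimizes the action for $V_0+V_{\xi^*}$, with a quadratic remainder.

Let $L\to\infty$ and use Lemma 1.2(ii). We obtain $V_1=V_0+V_{\xi^*}$, with $|\xi^*_{k,j}|\le1$, and a trajectory $\hat\gamma$ optimal on $\mathbb R$ for $V_1$, such that
$$
A_{V_1}(\hat\gamma+Y)-A_{V_1}(\hat\gamma)\ge\frac\varepsilon2\sum_k|\ell_k(\delta m)|^2 .\tag{14}
$$
Here $Y=(\delta m,\delta w)$ is any bounded perturbation with compact support such that $\hat\gamma+Y$ is admissible and has density bounded below. Property (14) is preserved under locally uniform limits of integer translates of $(V_1,\hat\gamma)$.

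*Step 2: optimal trajectories are close to $\hat\gamma$.* We claim that for every $\eta>0$ there are $L_1$ and $\delta>0$ with the following property. If $|V-V_1|\le\delta$ on $(k-L_1,k+L_1)$, then every trajectory optimal for $V$ on this interval is within $\eta$ of $\hat\gamma$ on the site $k$.

Otherwise, translation and Lemma 1.2(ii) produce two distinct trajectories optimal on $\mathbb R$ for one potential, one of which satisfies (14). By (14), (3) and (5),
$$
\sum_{p<k<q}d_k^2\le\frac C\varepsilon\,(d_p^2+d_q^2)\qquad\text{for all }p<q.\tag{15}
$$
Hence $\sum_kd_k^2<\infty$. Letting $p\to-\infty$ and $q\to+\infty$ in (15) then gives $d\equiv0$, a contradiction.

*Step 3: contraction.* Let $\gamma^0,\gamma^1$ be optimal for $V$ and within $\eta$ of $\hat\gamma$ on the sites $p,\dots,q$. Let $Y=\gamma^\theta-\gamma^0$, with transitions on the sites $p$ and $q$. By (3),
$$A_V(\gamma^0+Y)-A_V(\gamma^0)\le C(d_p^2+d_q^2).$$
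The first variations of $A_V$ at $\gamma^0$ and of $A_{V_1}$ at $\hat\gamma$ vanish in the direction $Y$. By the uniform continuity of $\mathcal L''$, the left-hand side above differs from that of (14) by $o(1)\sum_{p\le k\le q}d_k^2$ as $\eta\to0$. So, for $\eta$ small, (14) and (5) show that (15) holds for $\gamma^0,\gamma^1$.

With $S_i=\sum_{|k'-k|\le i}d_{k'}^2$, inequality (15) reads $S_{i-1}\le\frac C\varepsilon(S_i-S_{i-1})$. Therefore $d_k^2\le(1+\varepsilon/C)^{-r}S_r$, provided the trajectories are within $\eta$ of $\hat\gamma$ on the sites $k-r,\dots,k+r$.

Choose $r$ with $(2r+1)(1+\varepsilon/C)^{-r}\le1/4$, and set $L_0=L_1+r+2$. We have proved that, if $|V-V_1|\le\delta$ on $(k-L_0,k+L_0)$, any two trajectories optimal for $V$ on this interval satisfy
$$
d_k\le\frac12\max_{|i-k|\le r}d_i .\tag{16}
$$

*Step 4: conclusion.* If (16) holds for every $k$, iterating it gives the uniform turnpike property. This is the case for all $V$ in a neighbourhood of $V_1$. Since $V_1\to V_0$ in $C^l_b$ as $\varepsilon\to0$, the first statement follows.

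Now take $V_0=0$. By compactness, there are integers $k_0$ and $P>2L_0$ such that $V_1(k_0+\cdot)$ and $V_1(k_0+P+\cdot)$ differ by at most $\delta$ on $[-L_0,L_0]$. Let $V$ be the $P$-periodic extension of $V_1|_{[k_0,k_0+P]}$. It is smooth, because $V_1$ vanishes near the integers.

For $k_0\le k<k_0+P$ we have $|V-V_1|\le\delta$ on $(k-L_0,k+L_0)$. So (16) holds for these $k$, and by periodicity for all $k$. The turnpike is $P$-periodic by uniqueness. ∎

## 4. Appendix

The following bound adapts the semiconcavity argument of [24, Lemma 1.3]. For $N=1$ it applies to the first equation of (1).

**Lemma 4.1.** *Let $\mathcal V$ be a classical solution of*
$$
-\partial_t\mathcal V-\sum_i\Delta_{x_i}\mathcal V+\frac1N\sum_iH(x_i,ND_{x_i}\mathcal V)=f\qquad\text{in }(a,b)\times(\mathbb T^d)^N,
$$
*where $N|D^2_{x_ix_i}f|\le C$ for all $i$. Then $N|D_{x_i}\mathcal V|\le C_\delta$ for $t\le b-\delta$, uniformly in $N$. If $\mathcal V(b)=0$, the bound holds up to $t=b$.*

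*Proof.* By approximation we may assume that the data are smooth. Take $i=1$ and $a<t_0<t_1<b$ with $t_1-t_0\le1$. For a unit vector $e$, let $W=ND^2_{x_1x_1}\mathcal V\,e\cdot e$.

Maximize $(t_1-t)W$ over $t\in[t_0,t_1]$, $\mathbf x$ and $e$, and consider a positive maximum. At that point, periodicity in $x_1$ gives $N|D_{x_1}\mathcal V|\le CW$. Put $Q=N|D^2_{x_1x_1}\mathcal V\,e|\ge W$.

Differentiate the equation twice in the direction $e$ of $x_1$. The quadratic terms coming from the other variables are nonnegative, and Assumption 1 yields
$$
\bar C^{-1}Q^2\le\frac{W}{t_1-t}+C(1+W)^{1+\kappa}+C(1+W)^\kappa Q .
$$
Since $\kappa<1$, we get $(t_1-t)W\le C$. The gradient bound follows by periodicity. If $\mathcal V(b)=0$, we maximize $W$ itself on $[t_0,b]$. ∎

*Proof of Lemma 1.1.* Since the drift is locally bounded, $m$ is positive and locally Hölder continuous [2]. Let $\mathbf p=DH^*(x,-\alpha)$, where the gradient is taken in the second variable.

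Perturb $\gamma$ by smooth, compactly supported solutions $(\rho,\omega)$ of $\partial_t\rho-\Delta\rho+\operatorname{div}\omega=0$. Optimality gives
$$
\iint\big(F(x,m)+V-H(x,\mathbf p)\big)\rho-\mathbf p\cdot\omega=0 .
$$
Taking $\rho=0$ shows that $\mathbf p=Du$ for a periodic function $u$. Taking arbitrary $\rho$ of zero mean shows that $u$ solves the first equation of (1), after adding a function of time.

Parabolic regularity [22] gives $u\in C^{1,2}$, and Lemma 4.1 bounds $Du$ away from $t=b$. The stated bounds follow from the interior Hölder estimates and the Harnack inequality [2, 22]. ∎
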